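\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ol}{\mathcal O_{\rm loc}}
\newcommand{\Or}{\mathcal O_{\rm rap}}
\newcommand{\tW}{\widetilde W}
\newcommand{\tU}{\widetilde U}
\newcommand{\tH}{\widetilde H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fq}{\mathfrak q}
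\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Global stability of the cubic Klein-Gordon soliton]{Global codimension one stability and the sharp decay rate for the soliton of the 1D focusing cubic Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small, localized, even perturbations of the soliton of the focusing cubic Klein-Gordon equation on the line decay in $L^\infty$ for all times, provided they lie on the center-stable manifold. This was conjectured by L\"uhrmann and Schlag, who reached times $\exp(c\eps^{-1/3})$ for data of size $\eps$. Contrary to expectation, the logarithmic slow-down caused by the threshold resonance does not persist. The decay rate is $t^{-1/2}\min\{\eps+\eps^2\log t,1\}$. Along the rays $x=\pm\frac{\sqrt3}{2}t$ the amplitude is, to leading order, periodic in $\log t$, with a maximum that is independent of $\eps$. The proof combines a nonlinearly corrected vector field, a scale-invariant energy estimate, and the Lax connection of the sine-Gordon equation.
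\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

The focusing cubic Klein-Gordon equation
\begin{equation}\label{KG}
(\pt^2-\px^2+1)\phi=\phi^3,\qquad (t,x)\in\mathbb R\times\mathbb R,
\end{equation}
has the static soliton $Q(x)=\sqrt2\sech x$. The difference $\varphi=\phi-Q$ solves
\begin{equation}\label{pert}
(\pt^2+L)\varphi=N:=3Q\varphi^2+\varphi^3,\qquad L=-\px^2+1-3Q^2 .
\end{equation}
On even functions $L$ has a single eigenvalue $-\nu^2$, $\nu=\sqrt3$, and a resonance at the threshold $1$ of its continuous spectrum. The corresponding functions are
\[
Y_0=\tfrac{\sqrt3}{2}\sech^2x,\qquad Y_2=1-\tfrac32\sech^2x .
\]
We study the solutions with initial data
\begin{equation}\label{data}
(\phi,\pt\phi)|_{t=0}=(Q,0)+(\varphi_0,\varphi_1)+d\,(Y_0,\nu Y_0),
\end{equation}
where
\begin{equation}\label{hyp}
(\varphi_0,\varphi_1)\text{ is even},\qquad \jap{Y_0,\nu\varphi_0+\varphi_1}=0,\qquad \eps:=\|\jap x(\varphi_0,\varphi_1)\|_{H^4\times H^3}\le\eps_0 .
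\end{equation}
L\"uhrmann and Schlag \cite[Theorem 1.2]{LS} showed that for some $d$,
\begin{equation}\label{LSbound}
\|\phi(t)-Q\|_{L^\infty}\le C\eps\jap t^{-\frac12}\log(2+t)\qquad\text{for }0\le t\le\exp(c\eps^{-\frac13}).
\end{equation}
In \cite[Remark 1.4]{LS} they conjectured that this bound holds for all $t\ge0$ and a unique $d$, possibly for a smaller class of data. They also expected the logarithm to be essentially optimal as $t\to\infty$. We prove the conjecture for the original class of data, and we show that the logarithm saturates.

\begin{theorem}\label{thm1}
There are absolute constants $\eps_0,C>0$ such that, whenever \eqref{hyp} holds, there is exactly one $d\in\mathbb R$ for which the solution to \eqref{KG}, \eqref{data} exists for all $t\ge0$ and satisfies
\begin{equation}\label{main}
\|\phi(t)-Q\|_{L^\infty}\le\frac{C}{\jap t^{\frac12}}\min\bigl\{\eps+\eps^2\log(2+t),\,1\bigr\}\qquad\text{for all }t\ge0 .
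\end{equation}
Moreover, $|d|\le\eps^{3/2}$.
\end{theorem}

The second theorem describes this solution and shows that the rate is sharp as $t\to\infty$. Set
\[
\Gamma:=\frac{3\pi^2}{28}\sech^2\Bigl(\frac{\pi\sqrt3}{2}\Bigr)=0.01817\ldots
\]
Throughout, $o(1)$ denotes a quantity that tends to $0$ as $\eps\to0$, uniformly in the data and in all other variables, including time.

\begin{theorem}\label{thm2}
There is an absolute constant $c>0$ with the following property. For the solution in Theorem~\ref{thm1} there is $A\in\mathbb C$ with
\begin{equation}\label{Asize}
|A|=(8\pi)^{-\frac12}|\jap{Y_2,\varphi_0-i\varphi_1}|+O(\eps^{1+c})
\end{equation}
such that for $t\ge1$,
\begin{equation}\label{locasy}
\varphi(t,x)=2t^{-\frac12}\Re\bigl(Ae^{it-\frac32i|A|^2\log t}\bigr)Y_2(x)+O\bigl(\eps\jap x^2t^{-\frac12-c}\bigr).
\end{equation}
The function $\psi(t)=\varphi(t,\pm\frac{\sqrt3}{2}t)$ satisfies for $t\ge1$
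\begin{equation}\label{rayasy}
t\bigl(\psi^2+4\dot\psi^2\bigr)=-\frac{8}{3\pi}\log\Bigl(1-\frac{\Gamma}{1+\Gamma}\sin^2\bigl(\tfrac34\sqrt{1+\Gamma}\,|A|^2\log t\bigr)\Bigr)+o(1).
\end{equation}
If $A\ne0$, then
\begin{equation}\label{limsup}
\limsup_{t\to\infty}\,t^{\frac12}\|\phi(t)-Q\|_{L^\infty}=\Bigl(\frac{8}{3\pi}\log(1+\Gamma)\Bigr)^{\frac12}+o(1)=0.1236\ldots+o(1).
\end{equation}
\end{theorem}

Thus the perturbation decays at the linear rate $t^{-1/2}$, but for generic data the constant does not tend to zero with $\eps$.

\subsection{References}

For the nonlinearities $|\phi|^{p-1}\phi$, conditional asymptotic stability of the soliton is due to Krieger-Nakanishi-Schlag \cite{KNS} for $p>5$, and, locally in space, to Kowalczyk-Martel-Mu\~noz \cite{KMM} for $p>3$. Kairzhan-Pusateri \cite{KP} proved sharp decay for the nonlinearity $\phi^4$. There is no threshold resonance in these cases. For \eqref{KG}, the closest results are \cite{LS} and the work of Palacios-Pusateri \cite{PP}, who controlled a time average of the local energy of finite energy perturbations up to times $\exp(c\eps^{-\beta})$, $\beta<\frac43$. We know of no earlier decay result for all times.

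The logarithmic slow-down was established by Lindblad-L\"uhrmann-Soffer \cite{LLS} and Lindblad-L\"uhrmann-Schlag-Soffer \cite{LLSS} for models without the cubic term. An internal mode creates a similar singular source; see Delort-Masmoudi \cite{DM}. Chen-Diebou-Kairzhan-Pusateri \cite{CDKP} recently treated such a source globally in time when the non-localized nonlinearity is quartic.

\subsection{Main difficulties}

By \eqref{locasy}, the term $3Q\varphi^2$ contains a source proportional to
\begin{equation}\label{heur}
A^2\,t^{-1-3i|A|^2}e^{2it}.
\end{equation}
It emits waves with frequencies $\pm\sqrt3$, which accumulate along the rays $x=\pm\frac{\sqrt3}2t$. This has three consequences. First, the weighted energy grows like $t^{1/2}$, whereas the usual approach to modified scattering tolerates less than $t^{1/4}$. Second, the singularity at $\pm\sqrt3$ is critical for the scaling of the cubic Schr\"odinger equation, so no loss $t^\delta$ is admissible there. Third, when $\log t\simeq\eps^{-2}$, the amplitude on the rays has size one. From then on the focusing nonlinearity is not a perturbation, and one must exclude that it binds the emitted waves into a small soliton.

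\subsection{Overview of the proof}

As in \cite{KMM,LS1,LS} we remove the potential by Darboux transformations. Let $Z=t\px+x\pt$. In Section~\ref{s:weighted} we commute the equation on $x>0$ with $\pt(\sqrt3\pt+2\px)Z$, which annihilates the outgoing resonant waves to leading order. An explicit cubic correction cancels the commutator with the nonlinearity, and the boundary condition at $x=0$ is dissipative. The correction is suggested by the recursion operator of the sine-Gordon equation \cite{Ol}. The resulting estimate plays the role of the adapted norms of Germain-Pusateri \cite{GP} and of \cite{LS}. Localized terms are handled by local smoothing, as in Chen-Pusateri \cite{CP}.

In Section~\ref{s:away} we obtain asymptotics away from the rays. We use the ODE method of \cite{De,LiSo}, in an averaged form related to the wave packets of \cite{IT}. Section~\ref{s:near} contains a $B^{1/2}_{2,\infty}$ estimate near the rays that has no loss.

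The amplitude is determined in Section~\ref{s:hol}. Away from the soliton, $\sqrt6\varphi$ solves the sine-Gordon equation up to an error in $L^1_{t,x}$. Hence the Lax connection \cite{AKNS}, viewed as an $SO(3)$ connection, has almost trivial holonomy. Parallel transport along the time axis is a Rabi oscillation driven by \eqref{heur}, while transport across the ray is a Landau-Zener transition \cite{Ze}. Equating the two gives \eqref{rayasy}. The phase $t^{-3i|A|^2}$ detunes the Rabi oscillation, and this is why the amplitude stays bounded. The use of integrability for a nearby non-integrable equation is in the spirit of Deift-Zhou \cite{DZ}, and the use of the Lax pair along a time-like boundary is in the spirit of Fokas \cite{Fo}.

In Section~\ref{s:close} we close the bootstrap, which proves the conjecture. The remaining logarithm is removed in Section~\ref{s:log}.

\subsection{Further remarks}

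The solution in Theorem~\ref{thm1} stays $O(\eps)$-close to $Q$ in the energy norm. It therefore lies on the center-stable manifold of \cite[Theorem 2]{KMM}; see \cite[Theorem 1.1]{LS}. Our energy estimates use the small numerical value of $\Gamma$, so we make no claim for other quadratic coefficients.

\section{Preliminaries}

\subsection{Notation}

We shift time so that the data are given at $t=1$. By parity it suffices to consider $x\ge0$. We write $D=-i\px$, $\cP=\pt^2-\px^2+1$, and
\[
|g|_k=\sum_{|\beta|\le k}|\partial_{t,x}^\beta g|,\qquad \|g(t)\|_E^2=\int(g^2+g_t^2+g_x^2)\,dx .
\]
The Fourier transform is unitary. The symbol $t^{s+}$ stands for $t^s(1+\log t)^C$, and $c>0$ is a small absolute constant that may change from line to line. We fix $0\le\zeta\in C_c^\infty(0,1)$ with $\int\zeta=1$.

The symbol $O$ refers to pointwise bounds. For bounds averaged in time we write $g=\cO(m)$, $g=\Ol(m)$, or $g=\Or(m)$ if
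\[
\int_R^{2R}\|\jap x^kg(t)\|_{L^2}^2\,dt\les R\,m(R)^2\qquad\text{for all }R\ge1
\]
holds for $k=0$, for some $k\in\mathbb R$, or for every $k$, respectively. We use $\cO$ also for functions of $t$ alone. All integrals are restricted to the time interval $[1,T]$ under consideration.

\subsection{Estimates for the linear Klein-Gordon evolution}

Let $\rho=\sqrt{t^2-x^2}$ and $\xi_0=-x/\rho$. By \cite[Lemma 2.1]{LS1}, for $t\ge1$,
\begin{equation}\label{statph}
\bigl|e^{it\jap D}g(x)-t^{-\frac12}e^{i\frac\pi4+i\rho}\jap{\xi_0}^{\frac32}\hat g(\xi_0)\mathbf 1_{|x|<t}\bigr|\les t^{-\frac23}\|\jap xg\|_{H^2}.
\end{equation}
If $\cP\Psi=G_1+G_2$ on the line, then the local smoothing estimate
\begin{equation}\label{smooth}
\|\Psi_x(\cdot,x)\|_{L^2_t}+\jap x^{-1}\|\Psi_t(\cdot,x)-\Psi_t(\cdot,0)\|_{L^2_t}\les\|\Psi(1)\|_E+\|G_1\|_{L^1_tL^2_x}+\|G_2\|_{L^1_xL^2_t}
\end{equation}
holds for all $x$, and $G_2$ may be a measure in $x$. For free waves, and hence for $G_1$, this is Plancherel's theorem in $t$. For $G_2$ one takes the Fourier-Laplace transform in $t$ and uses the kernel $e^{-\varkappa|x-x'|}/2\varkappa$, where $\varkappa=\sqrt{1-\omega^2}$ and $\Re\varkappa\ge0$.

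\begin{lemma}\label{l:half}
Let $\cP\Psi=G_1+G_2$ on $[1,t]\times(0,\infty)$. At $x=0$ assume either $\Psi=0$, in which case set $g=0$, or $2\Psi_x-\sqrt3\Psi_t=g$. Put $\mathcal N=\|\Psi(1)\|_E+\|\jap x^2G_2\|_{L^2_{t,x}}+\|g\|_{L^2}$ and $\mathcal G=\|G_1\|_{L^1_tL^2_x}$. Then
\[
\|\Psi(t)\|_E\le C\mathcal N+\tfrac{11}{10}\mathcal G,\qquad \bigl\|\jap x^{-2}|\Psi|_1\bigr\|_{L^2_{t,x}}\les\mathcal N+\mathcal G .
\]
\end{lemma}

\begin{proof}
Apply \eqref{smooth} to the odd extension of $\Psi$ in the first case. In the second case apply it to the even extension, which has the additional source $-2\Psi_x(t,0)\delta_0$. This gives
\[
\|\Psi_x(\cdot,x)\|_{L^2}+\jap x^{-1}\|\Psi_t(\cdot,x)\|_{L^2}\les\mathcal N+\mathcal G+\|\Psi_t(\cdot,0)\|_{L^2}.
\]
The energy flux $-\Psi_t\Psi_x$ at $x=0$ equals $-\frac{\sqrt3}2\Psi_t^2-\frac12g\Psi_t$. Hence, for $s\le t$,
\[
\|\Psi(s)\|_E^2+\|\Psi_t(\cdot,0)\|_{L^2(1,s)}^2\le C\mathcal N(\mathcal N+\mathcal G)+2\int_1^s\|G_1\|_{L^2}\|\Psi\|_E .
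\]
So $\|\Psi\|_E\le C\sqrt{\mathcal N(\mathcal N+\mathcal G)}+\mathcal G$. This proves the first bound, and the second one for $\Psi_t$ and $\Psi_x$. To bound $\Psi$ itself, multiply the equation by $\jap x^{-4}\Psi$ and integrate by parts.
\end{proof}

\begin{lemma}\label{l:str}
Let $\Psi$ be the retarded solution to $\cP\Psi=G$, and let $\tau$ be a Lipschitz function on a subset of the $(t,x)$-plane. Then $\|\sup_{\{\tau=r\}}|\Psi|\,\|_{L^4(dr)}\les\|G\|_{L^1_tL^2_x}$.
\end{lemma}

\begin{proof}
By Minkowski's inequality it suffices to treat free waves of finite energy. The kernel of $e^{it\jap D}\jap D^{-2}$ is $O((1+|t|+|x|)^{-1/2})$. Choose one point $p(r)$ on each level set. Since $|p(r)-p(r')|\gtrsim|r-r'|$, the claim follows from $TT^*$ and the Hardy-Littlewood-Sobolev inequality.
\end{proof}

\subsection{Hyperbolic coordinates}

Let $t=\rho\cosh y$ and $x=\rho\sinh y$, so that $Z=\partial_y$ and $dt\,dx=\rho\,d\rho\,dy$. The resonant ray is $y=y_0$, where $\cosh y_0=2$ and $y_0=1.31\ldots$ Define
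\[
W=\rho^{\frac12}\varphi,\qquad U=\tfrac12e^{-i\rho}(W-iW_\rho),\qquad \cH=\partial_\rho^2+1+\tfrac1{4\rho^2}-\rho^{-2}\partial_y^2 .
\]
Then $W=2\Re(e^{i\rho}U)$, $U_\rho=-\frac i2e^{-i\rho}(W_{\rho\rho}+W)$, and
\begin{equation}\label{Weq}
\cH W=\rho^{-1}W^3+H,\qquad H=3\rho^{\frac12}Q(Q+\varphi)\varphi .
\end{equation}
We use the one-sided operators
\[
\Delta_hg(y)=g(y)-g(y-h),\qquad S_hg(y)=\int\zeta(s)g(y-hs)\,ds,\qquad g^\flat=S_{\rho^{-1/2}}g .
\]
On any left half-line, for $2\le p\le\infty$, $k\ge1$, and $\frac h2\le h'\le h$,
\begin{equation}\label{bern}
\|S_hg-S_{h'}g\|_{L^p}+h^k\|\partial_y^kS_hg\|_{L^p}\les h^{\frac1p-\frac12}\sup_{h''\le h}\|\Delta_{h''}g\|_{L^2}.
\end{equation}
Summing over dyadic scales, we see that if $\|\Delta_{h'}g\|_{L^2}\le Bh'^{1/2}$ for all $h'\le h$, then
\begin{equation}\label{besov}
\|g-S_hg\|_{L^p}+\|\Delta_hg\|_{L^p}\les Bh^{\frac1p},\qquad 2\le p<\infty .
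\end{equation}

\begin{lemma}\label{l:ode}
Let $h=\rho^{-1/3}$ or $h=\rho^{-1/2}$. Fix $y$, and set $g=S_hU(\rho,y)$ and
\[
\omega=h^{-1}\int_{y-h}^y\bigl(|U-g|+|U-g|^3\bigr)\,dy' .
\]
As long as $|g|\les1$, there is $\tilde g=g+O(|g|^3/\rho)$ with
\[
\partial_\rho\tilde g=-\tfrac{3i}{2\rho}|g|^2\tilde g+O\bigl(\rho^{-1}\omega+\rho^{-2}|g|+|S_hH|\bigr).
\]
\end{lemma}

\begin{proof}
The terms $\rho^{-2}S_hW_{yy}$ and $\rho^{-1}(S_h(W^3)-(S_hW)^3)$ are $O(\omega/\rho)$, and so is the term where $\partial_\rho$ falls on $h$. Hence $g_\rho=-\frac i{2\rho}e^{-i\rho}(2\Re e^{i\rho}g)^3$ up to the stated error. Take $\tilde g=g+\frac1{8\rho}(2g^3e^{2i\rho}-6|g|^2\bar ge^{-2i\rho}-\bar g^3e^{-4i\rho})$.
\end{proof}

\section{Darboux Transformations and the Transformed Equation}\label{s:darboux}

Let $\mathcal D_k=\px+k\tanh x$. Then $\mathcal D_2^*\mathcal D_2=L+3$, $\mathcal D_2\mathcal D_2^*=\mathcal D_1^*\mathcal D_1+3$, and $\mathcal D_1\mathcal D_1^*=1-\px^2$. With $\sigma(\xi)=((1+\xi^2)(4+\xi^2))^{-1/2}$ define
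\[
\cJ=\mathcal D_2^*\mathcal D_1^*\sigma(D)=(\px^2-3\tanh x\,\px+2-3\sech^2x)\sigma(D).
\]
By these identities, $\cJ$ is an isometry from $L^2$ onto the continuous spectral subspace of $L$. It preserves parity, and it satisfies $L\cJ=\cJ(1-\px^2)$ and $\cJ1=Y_2$. Therefore
\begin{equation}\label{weq}
\varphi=\cJ w+aY_0,\qquad \cP w=\cJ^*N,\qquad (\pt\mp\nu)a_\pm=\pm(2\nu)^{-1}\jap{Y_0,N},
\end{equation}
where $w=\cJ^*\varphi$ is even, $a_\pm=\frac12(a\pm\nu^{-1}a')$, and $a_+(1)=d$.

The multiplier $M=(\px^2-3\px+2)\sigma(D)$ is unitary, and
\begin{equation}\label{JM}
\cJ-M=3(1-\tanh x)\px\sigma(D)-3\sech^2x\,\sigma(D).
\end{equation}
The symbols of $\sigma(D)$ and $M$ are analytic in $|\Im\xi|<1$, so their kernels are $O(e^{-3|x|/4})$ at infinity. Fix a smooth $0\le\vartheta\le1$ with $\vartheta=0$ for $x\le1$ and $\vartheta=1$ for $x\ge2$. We will use two facts.
\begin{itemize}
\item[(J1)] The operators $\cJ-M\vartheta$ and $\cJ^*-M^*\vartheta$ turn $\Ol$ bounds for $|g|_k$ on the line into $\Or$ bounds for $k$ derivatives on $x>0$.
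\item[(J2)] We have $[Z,M]=[x,M]\pt$, and $[x,M]$ is a bounded multiplier. The same holds for $M^*$.
\end{itemize}

Finally, let $\fq=\cJ^*(3QY_2^2)$, and define the even functions
\[
g_0=(1-\px^2)^{-1}\fq,\qquad g_2=\tfrac{1}{2\sqrt3\,i}\,e^{-i\sqrt3|\cdot|}*\fq,\qquad\text{so that }(-\px^2-3)g_2=\fq .
\]
On $x>0$, up to terms that are $O(e^{-x/2})$ with all derivatives, $g_0$ vanishes, $g_2$ is a multiple of $e^{-i\sqrt3x}$, and $Mg_2=\gamma e^{-i\sqrt3x}$ with $|\gamma|^2=\frac\pi6|\hat\fq(\sqrt3)|^2$. The proof of \cite[Lemma 1.5]{LS} shows that the Fourier transform of $\mathcal D_1\mathcal D_2(3QY_2^2)$ at $\pm\sqrt3$ equals $-3\sqrt\pi\sech(\pi\sqrt3/2)$. Since $\sigma(\sqrt3)^2=\frac1{28}$,
\begin{equation}\label{gamma}
2|\gamma|^2=\Gamma .
\end{equation}

\section{Bootstrap Setup}

Let $0\le\chi(y)\le1$ be smooth, equal to $1$ for $|y-y_0|\le\frac12$, and supported in $|y-y_0|\le1$. Set $\tW=\chi W$ and $\tU=\chi U$. For $1\le\rho\le T$, norms in $y$ of these functions are taken over the half-line $y\le\operatorname{arcosh}(T/\rho)$. The truncation plays no role when $\rho\le T/100$. Put
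\[
\|g(\rho)\|_\cE^2=\int\Bigl(g_\rho^2+\bigl(1+\tfrac1{4\rho^2}\bigr)g^2+\rho^{-2}g_y^2\Bigr)dy .
\]
The boundary $t=T$ is space-like and the coefficients decrease in $\rho$. Hence
\begin{equation}\label{hypen}
\partial_\rho\|g\|_\cE^2\le2\int g_\rho\,\cH g\,dy .
\end{equation}

\begin{proposition}[Bootstrap bounds]\label{p:boot}
There are absolute constants $C_0,\eps_0$ with the following property. Assume \eqref{hyp}, and set $\eps_1=C_0\eps$. Suppose that the solution exists on $[1,T]$ and satisfies there the trapping condition
\begin{equation}\label{trap}
|a_+(t)|\le\eps^{\frac32}t^{-1},
\end{equation}
as well as
\begin{gather}
|\varphi|_1\le\eps_1t^{-\frac12}\min\{\jap x,1+\log t\},\label{B1}\\
3\int_s^t\|\varphi\|_{L^\infty}^2\le1+\tfrac1{15}\log\tfrac ts\qquad(s\le t),\label{B2}\\
\|\tU^\flat\|_{L^\infty}\le0.05,\qquad \|\Delta_h\tW\|_\cE\le\eps^{\frac12}h^{\frac12}\quad(0<h\le\rho^{-\frac12}).\label{B3}
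\end{gather}
Then \eqref{B1}--\eqref{B3} hold with $\eps_1$, $1$, $0.05$, $\eps^{1/2}$ replaced by $\frac12\eps_1$, $\frac12$, $0.045$, $\frac12\eps^{1/2}$.
\end{proposition}

These hypotheses are in force in Sections~\ref{s:basic}--\ref{s:hol}. There $\eps_1^2\le\eps$, and implicit constants do not depend on $C_0$ or $T$. Computations with boundary traces are justified by approximating the data by smooth data, for which the hypotheses hold on $[1,T]$ up to an arbitrarily small loss.

\section{Basic Bounds}\label{s:basic}

\begin{lemma}\label{l:basic}
We have $|a|_3\les\eps t^{-1}$, $\|\varphi\|_E\les\eps$, and
\[
\||w|_4\|_{L^2}+\||\varphi|_3\|_{L^2}\les\eps t^{0+},\qquad \|x|\varphi|_2\|_{L^2}\les\eps t^{1+},\qquad |w|_3+|\varphi|_3=\Ol(\eps_1t^{-\frac12+}).
\]
\end{lemma}

\begin{proof}
By \eqref{B1}, $|\jap{Y_0,N}|_1\les\eps_1^2/t$. With \eqref{weq} and \eqref{trap} this bounds $a$. Conservation of $\frac12\|\varphi_t\|_{L^2}^2+\frac12\jap{L\varphi,\varphi}-\int(Q\varphi^3+\frac14\varphi^4)$ then bounds $\|\varphi\|_E$.

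Suppose that $\||\varphi|_k\|_{L^2}\les\eps t^{0+}$ and $|\varphi|_k=\Ol(\eps_1t^{-1/2+})$ for some $k\le3$. This is true for $k=1$. In a product with at most three derivatives, at most one factor carries more than one derivative. So \eqref{B1} gives $|N|_k=\cO(\eps t^{-1+})$. The energy estimate and \eqref{smooth} yield $\||w|_{k+1}\|_{L^2}\les\eps t^{0+}$ and $|w_x|_k=\Ol(\eps t^{-1/2+})$, and $\pt^{k+1}w$ is bounded locally by means of the equation. This completes the induction.

Finally, $\cP(x\varphi)=\varphi^2\,x\varphi-2\varphi_x+3xQ(Q+\varphi)\varphi$. Gronwall's inequality and \eqref{B2} give $\|x\varphi\|_E\les\eps t$. Differentiating this equation once gives the remaining bound.
\end{proof}

\section{Weighted Energy Estimates}\label{s:weighted}

\subsection{A cubic correction}

\begin{lemma}\label{l:corr}
Let $\cA$ be a linear combination of $\pt^2$, $\pt\px$, $\px^2$. There is a cubic form $\mathcal C[u]$ in $(u,u_t,u_x)$, with coefficients linear in $(t,x)$, such that for every function $u$,
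\[
\bigl|\cP\mathcal C[u]+[\cA,3u^2]Zu\bigr|\les|u|_1^2|u|_2+(t+|x|)\bigl(|u|_1|u|_2|\cP u|+|u|_1^2|\cP u|_1\bigr).
\]
\end{lemma}

\begin{proof}
Let $p=\frac{t+x}2$ and $q=\frac{t-x}2$. Then $\cP=\partial_p\partial_q+1$ and $v:=Zu=pu_p-qu_q$. For $\cA=\partial_p\partial_q$ take $\mathcal C=-3u^2v$. The expression to be estimated then equals $-3u^2Z\cP u$.

For $\cA=\partial_p^2$ take $\mathcal C=6u_p\Xi$ with $\Xi=\frac12(pu_p^2+qu^2)$. We compute
\[
\Xi_p=u_pv_p-\tfrac12u_p^2+qu_p\cP u,\qquad \Xi_q=-uv+\tfrac12u^2+pu_p\cP u .
\]
Also $\cP(u_p\Xi)=\Xi\,\partial_p\cP u+u_{pp}\Xi_q+u_{pq}\Xi_p+u_p\partial_p\Xi_q$. Up to admissible terms that contain $\cP u$ or $\partial_p\cP u$, this gives
\[
\cP\mathcal C=-6(uu_p)_pv-12uu_pv_p+3u^2u_{pp}+9uu_p^2 .
\]
The first two terms equal $-[\partial_p^2,3u^2]v$. The case $\cA=\partial_q^2$ follows by exchanging $p$ and $q$, which changes the sign of $Z$.
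\end{proof}

\subsection{The main estimates}

Let $V=Zw$, an odd function, and let $\kappa(t)=\eps_1^2+\eps t^{-5/12}$. Define
\[
\alpha(t)=\int w\zeta\,dx,\qquad b=\tfrac12(\alpha-i\alpha'),\qquad w_2=2|b|^2g_0+2\Re(b^2g_2),
\]
and let $\mathcal L$ be the curve $x=4\log t$.

\begin{proposition}\label{p:weighted}
We have $|\varphi-\alpha Y_2|_3=\Ol(\eps t^{-1+})$ and
\begin{equation}\label{Vbounds}
\|V\|_E\les\kappa(t)t^{\frac12},\qquad \|(\px^2+3)V\|_E\les\eps t^{\frac1{12}} .
\end{equation}
Moreover, there is a real function $\alpha_1(t)$ with $|\alpha_1|_1\les\eps_1t^{-1/2}$ such that on $\mathcal L$,
\begin{equation}\label{oncurve}
\begin{aligned}
|\alpha_1''+\alpha_1|+\bigl|\varphi-\alpha_1-2\Re(\gamma b^2e^{-i\sqrt3x})\bigr|_1&=\cO(\eps_1t^{-\frac43}),\\
\bigl|Z\varphi-2\Re(-i\sqrt3\gamma\,tb^2e^{-i\sqrt3x})\bigr|_1&=\cO(\eps_1t^{-\frac13}).
\end{aligned}
\end{equation}
\end{proposition}

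\begin{proof}
We work on $x>0$. Call a term \emph{acceptable} if it is $\cO(\eps t^{-1+})+\Or(\eps t^{-1/2+})$. Such a term contributes $\eps t^{0+}$ to $\mathcal N+\mathcal G$ in Lemma~\ref{l:half}. Let $\cA$ have constant coefficients and order at most two. By (J1), (J2), and Lemma~\ref{l:basic},
\[
\cA Z\varphi=M\vartheta\cA V+\cO(\eps t^{0+})+\Or(\eps_1t^{\frac12+}).
\]
In the same way, $\cA Z\cJ^*(\varphi^3)-M^*\vartheta\cA Z(\varphi^3)$ is acceptable. Hence, up to acceptable terms,
\begin{equation}\label{AV}
\cP\cA V=M^*\vartheta\bigl(3\varphi^2M\vartheta\cA V+[\cA,3\varphi^2]Z\varphi\bigr)+\cA Z\cJ^*(3Q\varphi^2).
\end{equation}

\smallskip\noindent{\bf Step 1: Bounds for $V$ and $V_t$.}
Take $\cA=1$. The last term in \eqref{AV} is $\Or(\eps_1^2)$ by \eqref{B1}. Since $M$ is unitary, Lemma~\ref{l:half} gives
\[
\|V(t)\|_E\le C(\eps_1^2t^{\frac12}+\eps t^{0+})+\tfrac{11}{10}\int_1^t3\|\varphi\|_{L^\infty}^2\|V\|_E .
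\]
As $\frac{11}{10}\cdot\frac1{15}<\frac1{12}$, the first bound in \eqref{Vbounds} follows from \eqref{B2} and Gronwall's inequality. For $\cA=\pt$ the right side of \eqref{AV} is now $\cO(\eps t^{-1/2+})+\Or(\eps t^{0+})$. The local bound in Lemma~\ref{l:half} for $V$ and $V_t$, together with the equation, gives $|V|_2=\Ol(\eps t^{0+})$.

\smallskip\noindent{\bf Step 2: The quadratic source.}
Since $tw_x=V-xw_t$, we have $|w_x|_2=\Ol(\eps t^{-1+})$. By the equation, $|w_{tt}+w|_1=\Ol(\eps t^{-1+})$. Poincar\'e's inequality then gives $|w-\alpha|_3=\Ol(\eps t^{-1+})$, and the bound for $\varphi-\alpha Y_2$ follows. Testing the equation against $\zeta$ gives
\begin{equation}\label{bb}
|b|_2\les\eps_1t^{-\frac12},\qquad |b'-ib|_2=\cO(\eps t^{-1+}).
\end{equation}
Consequently
\begin{equation}\label{source}
|\cJ^*(3Q\varphi^2)-\alpha^2\fq|_3=\Or(\eps t^{-\frac32+}),\qquad |(b^2)'-2ib^2|_2+|(|b|^2)'|_2=\cO(\eps t^{-\frac32+}).
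\end{equation}
By Sobolev embedding in time, the local norm of $|\varphi|_2$ is $\les\eps_1t^{-1/2+}$ at every fixed time. With Lemma~\ref{l:basic} this gives
\begin{equation}\label{PV}
\||\cP V|_1\|_{L^2}\les\eps t^{0+}.
\end{equation}

\smallskip\noindent{\bf Step 3: The corrected unknown.}
Let $X=\sqrt3\pt+2\px$ and $\cA=\pt X$. With $\mathcal C$ from Lemma~\ref{l:corr}, set
\[
\Psi=\cA V+\vartheta M^*\vartheta\,\mathcal C[\varphi]-\mathcal Q,\qquad \mathcal Q=2\Re(tb^2k),\qquad k=4i(\px+i\sqrt3)g_2' .
\]
Since $g_2$ is outgoing, $k$ decays exponentially on $x>0$. Both corrections have $E$-norm $\les\eps t^{0+}$.

We have $(-\px^2-3)k=4i(\px+i\sqrt3)\fq'$ and $\alpha^2=2|b|^2+2\Re b^2$. So by \eqref{source}, $\cP\mathcal Q$ cancels the last term in \eqref{AV} up to acceptable terms. Since $\cP\varphi=\varphi^3+3Q(Q+\varphi)\varphi$, the error in Lemma~\ref{l:corr} is bounded by
\[
|\varphi|_1^2|\varphi|_2+(t+|x|)\bigl(|\varphi|_1^4+Q|\varphi|_1^2\bigr)|\varphi|_2 .
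\]
This is acceptable, and so are the terms produced by the cut-offs $\vartheta$. Thus $\cP\Psi-M^*\vartheta\,3\varphi^2M\vartheta\Psi$ is acceptable.

We turn to the boundary condition. The function $(2\px-\sqrt3\pt)\cA V=\pt(4\px^2-3\pt^2)V$ is odd, and so is $(2\px-2\sqrt3i)k=-8i\fq'$. Hence $2\Psi_x-\sqrt3\Psi_t=\cO(\eps t^{-1/2+})$ at $x=0$. Also $\|\Psi(1)\|_E\les\eps$ by \eqref{hyp}. As in Step 1 we obtain
\begin{equation}\label{Psi}
\|\Psi\|_E+\|\cA V\|_E\les\eps t^{\frac1{12}},\qquad |\Psi|_1=\Ol(\eps t^{-\frac5{12}})\qquad\text{on }x>0 .
\end{equation}

\smallskip\noindent{\bf Step 4: Conclusion.}
Modulo $\cP V$ and its first derivatives,
\begin{equation}\label{alg}
\begin{gathered}
(\px^2-1)XV\equiv\pt\cA V,\qquad (\px^2+3)V\equiv2\px XV-\sqrt3\cA V,\\
(\px^2+3)V_t\equiv(2\px-\sqrt3\pt)\cA V .
\end{gathered}
\end{equation}
By \eqref{PV}, \eqref{Psi}, and the first relation, $XV=m(t)e^{-x}$ up to an error of size $\eps t^{1/12}$ in $H^2(0,\infty)$. The odd function $(\px^2+3)V$ vanishes at $x=0$, so the second relation gives $|m|\les\eps t^{1/12}$. The second bound in \eqref{Vbounds} follows.

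Now let $\widetilde V=V-t\px w_2$, which is also odd. By \eqref{source} and \eqref{Psi}, $|\cP\widetilde V|_1+|\cA\widetilde V|_1=\Ol(\eps t^{-5/12})$. The same argument in weighted spaces gives this bound for $X\widetilde V$, $(\px^2+3)\widetilde V$, and $(\px^2+3)\widetilde V_t$. Solving the ODE from $x=0$, we get $\widetilde V=m_0(t)\sin\sqrt3x$ and $\widetilde V_t=m_1(t)\sin\sqrt3x$ up to errors of that size. The bound for $X\widetilde V$ then controls $m_0$ and $m_1$. So $\widetilde V$, $\widetilde V_t$, and their first two $x$-derivatives are $\Ol(\eps t^{-5/12})$.

Since $t\px(w-w_2)=\widetilde V-xw_t$, we obtain $|\px(w-w_2)|_1=\Ol(\eps_1t^{-17/12})$. Set $\alpha_1=\int(w-w_2)\zeta\,dx$. The bound for $\alpha_1''+\alpha_1$ follows from $\cP(w-w_2)=\Ol(\eps t^{-3/2+})$. Taking traces on $\mathcal L$ costs only powers of $\log t$, and $e^{-x/2}=t^{-2}$ on $\mathcal L$. With \eqref{JM} and (J2) this proves \eqref{oncurve}.
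\end{proof}

By \eqref{JM}, (J2), and \eqref{Vbounds}, in the region $x\ge4\log t$ we also have
\begin{equation}\label{Zphi}
\|Z\varphi\|_E\les\kappa(t)t^{\frac12},\qquad \|Z(\px^2+3)\varphi\|_{L^2}\les\eps t^{\frac1{12}} .
\end{equation}

\section{Asymptotics Away from the Resonant Rays}\label{s:away}

\begin{proposition}\label{p:away}
For $x\ge0$ outside the sector $|y-y_0|<\frac1{10}$ we have $|\varphi|_1\les\eps t^{-1/2}$. There is $A\in\mathbb C$ with $|A|\les\eps$ such that \eqref{locasy} holds on $[1,T]$ and
\begin{equation}\label{basy}
b(t)=At^{-\frac12-\frac32i|A|^2}e^{it}+O(\eps t^{-\frac12-c}).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{l:basic} we may assume $t\ge t_0$, with $t_0$ a large absolute constant. Let $f=\frac12e^{-it\jap D}(w-i\jap D^{-1}w_t)$. A computation gives
\[
2ie^{it\jap D}x\jap Df=V-i\jap D^{-1}V_t+i\jap D^{-1}x\cP w .
\]
Since $\|x\cP w\|_{H^2}\les\eps t^{0+}$, \eqref{Vbounds} yields
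\[
\|\partial_\xi\hat f\|_{L^2}\les\eps t^{\frac12},\qquad \|\jap\xi^2(\xi^2-3)\partial_\xi\hat f\|_{L^2}\les\eps t^{\frac1{12}} .
\]
Split $f=f_1+f_2$ smoothly, with $\hat f_2$ supported where $||\operatorname{arsinh}\xi|-y_0|\le\frac1{20}$ and with $\hat f_1=0$ near $\pm\sqrt3$. Then $\|\jap xf_1\|_{H^4}\les\eps t^{1/12}$ and $\|\partial_\xi\hat f_2\|_{L^1}\les\eps t^{7/24}$. Outside $|y-y_0|<\frac1{15}$, one integration by parts bounds the contribution of $f_2$ by $\eps t^{-17/24}$. There \eqref{statph} and \eqref{JM} give, for $|\beta|\le1$,
\begin{equation}\label{offray}
\partial^\beta\varphi=2\rho^{-\frac12}\Re\bigl((i\nabla\rho)^\beta e^{i\rho}F\bigr)\mathbf 1_{x<t}+O\bigl(\eps t^{-\frac7{12}}+\eps t^{-\frac5{12}}e^{-x}\bigr),
\end{equation}
where $F(t,y)=e^{i\pi/4}\jap\xi M(\xi)\hat f_1(t,\xi)$ with $\xi=-\sinh y$. Here we used that the analogous formula for $w$, without $M$ and without the last term, gives $|w|_1\les\eps\jap xt^{-5/12}$. We have $\|\jap D\pt f\|_{L^2}\les\eps_1^2t^{-1+}$. The inequality $\|g\|_{L^\infty}^2\le\|g\|_{L^2}\|g'\|_{L^2}$ therefore gives, for $t'\simeq t$,
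\begin{equation}\label{Fb}
\begin{gathered}
|F|\les\eps t^{\frac1{24}+}\cosh^{-3}y,\qquad |F(t,y)-F(t,y')|\les\eps t^{\frac1{12}}|y-y'|^{\frac12},\\
|F(t,y)-F(t',y)|\les\eps_1\eps^{\frac12}t^{\frac1{12}}|1-t'/t|^{\frac12}.
\end{gathered}
\end{equation}

We claim that $|F|\les\eps\cosh^{-3/2}y$ for $|y-y_0|\ge\frac1{10}$. This follows from \eqref{Fb} when $t\le t_1:=\max\{t_0,\cosh^{30}y\}$. For $t\ge t_1$, \eqref{offray} gives
\begin{equation}\label{UF}
U=F(t,|y|)+O\bigl(\eps t^{-\frac1{12}}\cosh^{\frac12}y+\eps t^{\frac1{12}}e^{-|x|/2}\bigr).
\end{equation}
Apply Lemma~\ref{l:ode} with $h=\rho^{-1/3}$. By \eqref{Fb} and \eqref{UF}, $\omega+|g-F|\les\eps t^{-1/12}\cosh^{1/2}y$.

The term $S_hH$ is exponentially small in $t$ for $y\ge1$. For $y\le1$ insert $\varphi=\alpha Y_2+\Ol(\eps t^{-1+})$ into $H$, and use $x$ as the variable of integration in $S_h$. Freezing $\alpha$, the kernel, and the Jacobian at $x=0$ costs $O(\eps\rho^{-5/4})$. The frozen linear term vanishes because $\int Q^2Y_2\,dx=0$. The remaining terms have norm $\les\eps R^{-1/6+}$ in $L^1(R\le\rho\le2R)$.

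The errors in Lemma~\ref{l:ode} thus have integral $\les\eps\cosh^{-2}y$ over $t\ge t_1$, and the claim follows. (Near $y=0$ the average $S_h$ involves times up to $t(1+\rho^{-2/3})$. We stop the ODE that much before $T$ and use \eqref{Fb} on the remaining interval.) The claim improves the local bound to $|w|_1\les\eps\jap xt^{-1/2}$. So the last terms in \eqref{offray} and \eqref{UF} improve by the factor $t^{-1/12}$, and the bound for $|\varphi|_1$ follows.

The errors decay like a power of $\rho$. Hence at $y=0$, $|g|^2$ is within $O(\eps^2\rho^{-c})$ of a constant $|A|^2$, and $F(t,0)=At^{-\frac32i|A|^2}+O(\eps t^{-c})$. Inserting this into the formula for $w$ gives \eqref{locasy} and \eqref{basy}.
\end{proof}

\section{Scale-Invariant Estimates Near the Resonant Rays}\label{s:near}

Put $\mu(h)=\eps_1^2+\eps h^{1/20}$. The goal of this section is the following estimate.

\begin{proposition}\label{p:near}
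For $0<h\le\rho^{-1/2}$,
\begin{equation}\label{noloss}
\|\Delta_h\tW(\rho)\|_\cE\les\mu(h)h^{\frac12}\min\{1,h\rho\}^{\frac25}.
\end{equation}
\end{proposition}

\subsection{Preliminaries}

We have $\cH\tW=\rho^{-1}\tW^3+\tH$ with
\[
\tH=-\rho^{-2}(2\chi'W_y+\chi''W)+\rho^{-1}(\chi-\chi^3)W^3+\chi H .
\]
Therefore
\begin{equation}\label{diffeq}
\cH\Delta_h\tW=\rho^{-1}\Pi_h\Delta_h\tW+\Delta_h\tH,\qquad \Pi_h=\tW^2+\tW\,\tW(\cdot-h)+\tW(\cdot-h)^2 .
\end{equation}
Let $\|G\|_R^2=R\int_R^{2R}\|G\|_{L^2}^2\,d\rho$. This norm dominates the $L^1_\rho L^2_y$ norm on $[R,2R]$. On this interval we write $\lambda=hR^{1/2}$.

\begin{lemma}\label{l:force}
For $0<h\le1$,
\begin{equation}\label{force}
\|\Delta_h\tH\|_R\les\mu(h)h^{\frac12}\cdot\begin{cases}(hR)^{2/5},&hR\le1,\\ (hR)^{-2/5}+\lambda^{1/6},&hR\ge1.\end{cases}
\end{equation}
For $\lambda\les1$, in the region $\rho\simeq R$,
\begin{equation}\label{strich}
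\bigl\||\Delta_h\tW|+|\tW-S_h\tW|\bigr\|_{L^4(d\rho/\rho;L^\infty_y)}\les\eps^{\frac12}\lambda^{\frac13},\qquad \|\tW-\tW^\flat\|_{L^4(d\rho/\rho;L^\infty_y)}\les\eps^{\frac12}.
\end{equation}
The bounds \eqref{strich} also hold in $L^4(dt/t;L^\infty_x)$.
\end{lemma}

\begin{proof}
The term $\chi H$ is exponentially small. Near the set where $0<\chi<1$ we have $|W|\les\eps$ by Proposition~\ref{p:away}. So \eqref{Zphi} gives $\|\partial_y\tH\|_R\les\kappa(R)R^{1/2}$, which proves the case $hR\le1$.

Using $t\px=Z-x\pt$ twice, we find for bounded $y$ that
\[
(\px^2+3)\varphi=(3-\sinh^2y)\varphi+O\bigl(t^{-1}(|Z\varphi|_1+|\varphi|_1)+|\cP\varphi|\bigr).
\]
By \eqref{Zphi}, near the set where $0<\chi<1$ we can therefore write $W=W_1+W_2$ with $\|\rho^{-1}\partial_yW_1\|_R\les\eps R^{1/12}$ and $\|\rho^{-1}W_2\|_R\les\kappa(R)R^{-1/2}$. Hence $\|\Delta_h\tH\|_R\les\kappa(R)R^{-1/2}+\eps hR^{1/12}$, which proves the case $hR\ge1$.

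By \eqref{B3} and \eqref{bern}, $\|S_h\tU\|_{L^\infty}\les1+|\log\lambda|$. With \eqref{besov} for $p=2,6$, this gives $\|\cH\Delta_h\tW\|_R\les\eps^{1/2}h^{1/2}(1+|\log\lambda|)^2$. Multiply $\rho^{-1/2}\Delta_h\tW$ by a smooth cut-off to $\rho\ge R/2$. The set $\{t\le T,\ t^2-x^2\le4R^2\}$ contains the past of each of its points, so we may restrict the source to this set. Lemma~\ref{l:str} with $\tau=\rho$ or $\tau=t$ then bounds the norm of $\Delta_h\tW$ in \eqref{strich} by $\eps^{1/2}R^{1/4}h^{1/2}(1+|\log\lambda|)^2$. For $R\les1$ use Sobolev embedding instead. The other two bounds follow by averaging in $h$.
\end{proof}

Since $|\tW^\flat|\le\frac1{10}$ and $\frac3{100}<\frac1{30}$, it follows that
\begin{equation}\label{gron}
\int_{\rho_1}^{\rho_2}\|\Pi_h\|_{L^\infty}\frac{d\rho}\rho\le1+\tfrac1{30}\log\frac{\rho_2}{\rho_1}.
\end{equation}
This alone would lose a power of $\rho$. The next lemma shows that there is no loss before the time $h^{-2}$.

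\begin{lemma}\label{l:osc}
Let $h^{-1}\le R\le h^{-2}$ and $\ell=\lambda^{1/3}R^{-1/2}$. Let $I\subset[R,2R]\cap[1,T/100]$ be an interval. Suppose that $v$ is real, supported in $|y-y_0|\le2$, and that
\[
\sup_I\|v\|_\cE+\|\cH v\|_{L^1(I;L^2)}+\lambda^{-\frac3{10}}\sup_I\|S_\ell v\|_\cE\le B .
\]
Then
\[
\Bigl|\int_I\!\int\rho^{-1}\Pi_h\,vv_\rho\,dy\,d\rho\Bigr|\les\bigl(\lambda^{\frac14}+\eps^{\frac12}\lambda^{\frac1{90}}\bigr)B^2 .
\]
\end{lemma}

\begin{proof}
Let $m=\lambda^{1/30}R^{-1/2}$, $U_m=S_m\tU$, and $\Lambda=1+|\log\lambda|$. By \eqref{B3}, \eqref{bern}, \eqref{besov}, and the equation,
\[
|U_m|\les\Lambda,\qquad |\partial_yU_m|\les m^{-1},\qquad \int_I\|\partial_\rho U_m\|_{L^\infty}\,d\rho\les\frac1{Rm^2}+\Lambda^3\les\lambda^{-\frac1{15}} .
\]
By \eqref{strich}, replacing $\Pi_h$ by $3(S_m\tW)^2=6|U_m|^2+6\Re(U_m^2e^{2i\rho})$ costs $\eps^{1/2}\lambda^{1/90}B^2$. Replacing $v$ by $v-S_\ell v$ then costs $\Lambda^2\lambda^{3/10}B^2$. So we may assume that $v=G_y$, where $\sup_I\|G\|_\cE+\|\cH G\|_{L^1L^2}\les\ell B$.

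Both $vv_\rho$ and $e^{2i\rho}v(v_\rho+iv)$ are $\rho$-derivatives. After an integration by parts, they contribute $O(R^{-1}\Lambda^2\lambda^{-1/15}B^2)$ against $\rho^{-1}|U_m|^2$ and $\rho^{-1}U_m^2$, respectively. This suffices because $R^{-1}\le\lambda^2$. It remains to treat $\rho^{-1}U_m^2e^{2i\rho}v(v_\rho-iv)$.

Set $\Omega=e^{i\rho}(G_\rho-iG)$. Then $\Omega_y=e^{i\rho}(v_\rho-iv)$ and $\Omega_\rho=e^{i\rho}(\rho^{-2}v_y+\cH G-\frac1{4\rho^2}G)$. Integrating by parts in $y$,
\begin{align*}
\int\rho^{-1}U_m^2e^{2i\rho}v(v_\rho-iv)={}&-\frac d{d\rho}\int\frac\rho2U_m^2\Omega^2+\int\partial_\rho\Bigl(\frac\rho2U_m^2\Bigr)\Omega^2\\
&+\int\rho\,U_m^2\Omega e^{i\rho}\Bigl(\cH G-\frac G{4\rho^2}\Bigr)-\int\rho^{-1}\partial_y(U_m^2)\,\Omega e^{i\rho}v .
\end{align*}
After integration over $I$, the first three terms are $\les\Lambda^2\lambda^{-1/15}R\ell^2B^2=\Lambda^2\lambda^{3/5}B^2$. The last one is $\les\Lambda\ell m^{-1}B^2=\Lambda\lambda^{3/10}B^2$.
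\end{proof}

\subsection{Proof of Proposition~\ref{p:near}}

Let $e(\rho,h)=\|\Delta_h\tW(\rho)\|_\cE/(\mu(h)h^{1/2})$ and
\[
\mathfrak X=1+\sup_{1\le\rho\le T,\ 0<h\le1}\frac{e(\rho,h)}{(1+h^2\rho)^{1/12}}<\infty .
\]
We have $\|\Delta_h\tW(1)\|_\cE\les\eps h$. For $\rho\le h^{-1}$, \eqref{hypen}, \eqref{force}, and \eqref{gron} give $e\les(h\rho)^{2/5}$.

Let $K$ be large, and let $h^{-1}\le R\le(Kh)^{-2}$. By \eqref{bern},
\begin{equation}\label{low}
\|S_\ell\Delta_h\tW\|_\cE\les\frac h\ell\,\mathfrak X\mu(\ell)\ell^{\frac12}\le\mathfrak X\mu(h)h^{\frac12}(h/\ell)^{\frac9{20}}=\mathfrak X\mu(h)h^{\frac12}\lambda^{\frac3{10}} .
\end{equation}
So Lemma~\ref{l:osc} applies to $\Delta_h\tW$ with $B\simeq\mathfrak X\mu(h)h^{1/2}$. Summing \eqref{hypen} over dyadic $R$, we obtain
\[
e^2\les\mathfrak X+(K^{-\frac14}+\eps^{\frac12})\mathfrak X^2\qquad\text{for }\rho\le\min\{(Kh)^{-2},T/100\}.
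\]
For larger $\rho$ we use \eqref{force} and \eqref{gron} again. Altogether,
\[
\mathfrak X\les K^{\frac1{15}}\bigl(\mathfrak X^{\frac12}+(K^{-\frac18}+\eps^{\frac14})\mathfrak X\bigr).
\]
Choosing first $K$ large and then $\eps$ small gives $\mathfrak X\les1$. \qed

\subsection{Consequences}

Apply Lemma~\ref{l:ode} with $h=\rho^{-1/2}$, for $|y-y_0|\le\frac15$ and large $\rho$. There $S_hH$ is exponentially small. By \eqref{noloss}, \eqref{bern}, and \eqref{besov},
\begin{equation}\label{omega}
\|\omega\|_{L^\infty_y}\les\mu(\rho^{-\frac12}),\qquad \|\omega\|_{L^2_y}\les\eps\rho^{-\frac14}.
\end{equation}
For the other values of $y$, and for bounded $\rho$, we already know that $|\tU^\flat|\les\eps$. Hence
\begin{equation}\label{Uflat}
|\tU^\flat|\les\eps+\eps_1^2\log\rho .
\end{equation}
Summing \eqref{bern} with $p=\infty$ over dyadic $h\le\rho^{-1/2}$, for $\tW$, $\tW_\rho$, and $\rho^{-1}\tW_y$, we get
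\begin{equation}\label{logbound}
|\varphi|_1\les t^{-\frac12}(\eps+\eps_1^2\log t)\qquad\text{for }|y-y_0|\le\tfrac12 .
\end{equation}

\section{The Amplitude Near the Resonant Rays}\label{s:hol}

\begin{proposition}\label{p:hol}
For $1\le\rho\le T/100$ and $|y_*-y_0|\le\frac15$,
\[
e^{-3\pi|U^\flat(\rho,y_*)|^2}=1-\frac\Gamma{1+\Gamma}\sin^2\Bigl(\tfrac32\sqrt{1+\Gamma}\,|A|^2\log\frac1{|y_*-y_0|+\rho^{-1/2}}\Bigr)+o(1).
\]
\end{proposition}

\subsection{The connection}

Let $u=\sqrt6\varphi$. For $\theta\in\mathbb R$ put
\[
\Theta=t\cosh\theta-x\sinh\theta=\rho\cosh(y-\theta),\qquad \Theta^*=x\cosh\theta-t\sinh\theta=\rho\sinh(y-\theta),
\]
and define the $\mathbb R^3$-valued one-form
\[
\mathbf A=\tfrac12(u_x\,dt+u_t\,dx)\,\mathbf e_1+\sin\tfrac u2\,d\Theta^*\,\mathbf e_2+\cos\tfrac u2\,d\Theta\,\mathbf e_3 .
\]
We transport unit vectors $n\in\mathbb R^3$ by $dn=\mathbf A\times n$. A direct computation in the null coordinates of Lemma~\ref{l:corr} gives the curvature
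\[
\partial_p\mathbf A_q-\partial_q\mathbf A_p-\mathbf A_p\times\mathbf A_q=-(u_{tt}-u_{xx}+\sin u)\,\mathbf e_1=O(|\varphi|^5+Q|\varphi|).
\]
By \eqref{B1} and Lemma~\ref{l:basic}, its $L^1$ norm over $\{x\ge4\log t\}$ is $O(\eps)$. Transport acts by rotations, so the holonomy of a simple loop differs from the identity by at most the $L^1$ norm of the curvature inside the loop. For the same reason, changing $\mathbf A$ along a path changes the transport by at most the $L^1$ norm of the change.

Along a path, write $\fa=A_1+iA_2$ and $\fd=A_3$ for the components of $\mathbf A$, and $m=n_1+in_2$. Then
\begin{equation}\label{bloch}
m'=i\fd m-i\fa n_3,\qquad n_3'=\Im(\bar\fa m).
\end{equation}

\begin{lemma}\label{l:adi}
Let $\fa=\fa_1+\fa_2$. Let $f_1,f_2$ be any functions, and set $f=f_1+f_2$ and $r_j=f_j'-i\fd f_j-\fa_j$. Then $\tilde n=n_3-\Im(\bar fm)-\frac12(|f|^2-|f_2|^2)n_3$ satisfies
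\[
|\tilde n'|\les(1+|f|)|r_1|+(1+|f_1|)|r_2|+|f_2||\fa_2|+|f_1|(|f_1|+|f_2|)|\fa| .
\]
\end{lemma}

\begin{proof}
Use $(n_3-\Im\bar fm)'=n_3\Re(\bar f\fa)-\Im((\bar r_1+\bar r_2)m)$ and $\frac12(|f|^2)'=\Re\bar f(\fa+r_1+r_2)$, together with the analogous formula for $|f_2|^2$.
\end{proof}

We also need the Landau-Zener formula \cite{Ze}. Let $\fa$ be constant, let $\fd(\eta)=\eta$, and let $\mathcal R$ be the rotation defined by \eqref{bloch} on $[-K,K']$. Then
\begin{equation}\label{LZ}
\jap{\mathcal R\mathbf e_3,\mathbf e_3}\to2e^{-\pi|\fa|^2/2}-1\qquad\text{as }K,K'\to\infty .
\end{equation}
The convergence is uniform for bounded $\fa$, by Lemma~\ref{l:adi} with $f_1=i\fa/\eta$ and $\fa_2=f_2=0$.

\subsection{Proof of Proposition~\ref{p:hol}}

If $\rho\le e^{1/\eps}$, both sides are $1+o(1)$ by \eqref{Uflat}. So let $\rho\ge e^{1/\eps}$. Take $\theta=y_*+\rho^{-1/2}\varsigma$ with $\varsigma\in[0,1]$, and put $t_\pm=\rho\cosh(y_0\pm\frac12)$. We transport $n=\mathbf e_3$ from $(t,x)=(1,0)$ along the following path:
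\begin{itemize}
\item[(a)] the curve $\mathcal L$ up to time $t_-$;
\item[(b)] the line $t=t_-$ up to $y=y_0-\frac12$;
\item[(c)] the hyperbola with the given $\rho$, up to $y=y_0+\frac12$;
\item[(d)] the line $t=t_+$ to $x=+\infty$.
\end{itemize}
Along $t=1$ we have $\|\fa\|_{L^1}\les\eps$, and along vertical segments $\fa\to0$ as $x\to\infty$. Hence
\begin{equation}\label{end}
n_3=1+o(1)\qquad\text{at the end of (d)}.
\end{equation}

\smallskip\noindent{\bf Step 1: The curve $\mathcal L$.}
Let $k=\sinh\theta$, $k_0=\cosh\theta$, and $u_1=\sqrt6\alpha_1$. Let $u_2=2\Re(\beta_2e^{i\Theta_0})$, where $\beta_2=\sqrt6\gamma A^2t^{-1-3i|A|^2}$ and $\Theta_0=2t-\sqrt3x$. In this step we discard terms that are $O(\eps_1)$ in $L^1_t$. By \eqref{oncurve} and \eqref{basy},
\[
\fa=-\tfrac{ik}2u_1+\tfrac12(\px u_2-iku_2),\qquad \fd=\dot\Theta-\tfrac{k_0}8u_1^2,\qquad u_1''=-u_1,
\]
where the dot denotes the $t$-derivative along $\mathcal L$.

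We first remove $u_1$. Let $\mathbf a=(0,-\frac k2u_1,0)$ and $\mathbf g=\frac1{2k}(k_0u_1,-u_1',0)$. Then $\mathbf g'=\mathbf a+k_0\mathbf e_3\times\mathbf g$. Substituting $n=e^{\mathbf g\times}\hat n$ replaces $\mathbf A$ by
\[
\mathbf A-\mathbf g\times\mathbf A+\tfrac12\mathbf g\times(\mathbf g\times\mathbf A)-\mathbf g'+\tfrac12\mathbf g\times\mathbf g' .
\]
The terms linear in $u_1$ cancel. The quadratic terms add up to $-\frac{k_0}8u_1^2\mathbf e_3-\frac12\mathbf g\times\mathbf a=0$. Since $|\mathbf g|\les\eps_1$, we may set $u_1=0$. After the substitution $m\mapsto e^{i\Theta}m$ we are left with $\fd=0$ and
\[
\fa=-\tfrac i2(k+\sqrt3)\beta_2e^{i(\Theta_0-\Theta)}-\tfrac i2(k-\sqrt3)\bar\beta_2e^{-i(\Theta_0+\Theta)} .
\]

Here $\Theta_0-\Theta=(2-k_0)t-4(\sqrt3-k)\log t$. Let $t_\theta=\min\{t_-,|\theta-y_0|^{-1}\}$. For $t\ge t_\theta$, $\fa$ is $O(\eps^2/t)$ and has a primitive of size $O(\eps^2t_\theta/t)$. An integration by parts shows that $n_3$ changes by $O(\eps^2)$ on $[t_\theta,t_-]$. On $[1,t_\theta]$ we have $\fa=-i\sqrt3\beta_2$ up to $O(\eps^2)$ in $L^1$.

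Now use the variable $\log t$ and substitute $m\mapsto t^{-3i|A|^2}m$. Then \eqref{bloch} has the constant coefficients $\fd=3|A|^2$ and $|\fa|=\sqrt{18}|\gamma||A|^2=3\sqrt\Gamma|A|^2$, by \eqref{gamma}. This is a uniform rotation. Hence, at the end of (a),
\begin{equation}\label{rabi}
\frac{1+n_3}2=1-\frac\Gamma{1+\Gamma}\sin^2\bigl(\tfrac32\sqrt{1+\Gamma}\,|A|^2\log t_\theta\bigr)+o(1).
\end{equation}

\smallskip\noindent{\bf Step 2: The lines (b) and (d).}
On these lines $|\Theta^*|\gtrsim t+x$. Take $\fa_2=f_2=0$ and
\[
f_1=\frac{i(tu_t+xu_x)-\Theta u}{2\Theta^*}=O(|u|_1).
\]
When $\theta=0$, one computes
\begin{align*}
(\pt-i)f_1&=\tfrac12u_x+\tfrac i{2x}\bigl(\px Zu+iu+t\cP u\bigr),\\
\px f_1&=\tfrac12(u_t+iu)+\tfrac i{2x}\bigl((\pt+i)Zu-u_x-x\cP u\bigr)-\tfrac{it}{2x^2}(u_t+iu).
\end{align*}
The first terms on the right form the linear part of $\fa$. By Lorentz covariance, for our $\theta$,
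\[
|r_1|\les(t+x)^{-1}(|Zu|_1+|u|_1)+|\cP u|+|u|_1^3 .
\]
By \eqref{Zphi} and Lemma~\ref{l:basic}, this is $O(\eps)$ in $L^1_x$. So by Lemma~\ref{l:adi}, $n_3$ changes by $o(1)$ on (b) and on (d).

\smallskip\noindent{\bf Step 3: The hyperbola.}
Use the parameter $\eta=\rho^{1/2}(y-y_*)$. Up to $o(1)$ in $L^1$,
\[
\fa=\tfrac{\sqrt6}2\bigl(W_\rho+iW\cosh(y-\theta)\bigr),\qquad \fd=\Theta_\eta\cos\tfrac u2,\qquad \Theta_\eta=\rho^{\frac12}\sinh(y-\theta).
\]
Let $K$ be large, and consider a zone $J\le\pm\eta\le2J$ with $J\ge K$. There $|\Theta_\eta|\simeq J$, and $\sup_\varsigma|\fd-\Theta_\eta|\les J\rho^{-1}W^2$ has bounded integral. Let $h=\rho^{-1/2}J^{-2/3}$. Define $\fa_1$ by replacing $W,W_\rho$ with $S_h\tW,S_h\tW_\rho$. By \eqref{B3} and \eqref{bern}, with majorants independent of $\varsigma$,
\[
|\fa_1|\les\log J,\qquad \|\partial_\eta\fa_1\|_{L^2}\les J^{\frac13},\qquad \|\fa_2\|_{L^2}\les J^{-\frac13}.
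\]
Take $f_1=i\fa_1/\Theta_\eta$ and $f_2=e^{i\Theta}\int_{\pm J}^\eta e^{-i\Theta}\fa_2$. Then $|f_1|\les J^{-1}\log J$, $\int\sup_\varsigma|r_1|\les J^{-1/6}$, and $|r_2|=|\fd-\Theta_\eta||f_2|$.

The $\varsigma$-derivative of $\Theta(\eta)-\Theta(\eta')$ has size $|\eta-\eta'|$, and the higher derivatives are $O(|\eta-\eta'|)$. Two integrations by parts in $\varsigma$ and Schur's test give $\|f_2(\eta)\|_{L^2_\varsigma}\les J^{-1/3}$ for each $\eta$. By Lemma~\ref{l:adi}, the change of $n_3$ across the zone is $O(J^{-1/6})$ in $L^1_\varsigma$. Summing over the zones, the total change on $|\eta|\ge K$ is $O(K^{-1/6})$ in $L^1_\varsigma$.

For at least half of all $\varsigma\in[0,1]$ we have $|\theta-y_0|\simeq|y_*-y_0|+\rho^{-1/2}$. Among these we fix one for which the total change is $O(K^{-1/6})$.

On $|\eta|\le K$, with $K$ fixed, \eqref{B3} gives $\fa=i\sqrt6e^{i\rho}U^\flat(\rho,y_*)$ and $\fd=\eta-\varsigma$, up to $o(1)$ in $L^1$. By \eqref{end}, $n=\mathbf e_3+O(K^{-1/12})+o(1)$ at $\eta=K$. So by \eqref{LZ}, at $\eta=-K$ we have $\frac12(1+n_3)=e^{-3\pi|U^\flat|^2}$, up to $o(1)$ and an error that vanishes as $K\to\infty$. Comparing with \eqref{rabi} proves the proposition. \qed

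\section{Closing the Bootstrap}\label{s:close}

\begin{proof}[Proof of Proposition~\ref{p:boot}]
Proposition~\ref{p:away} and \eqref{logbound} improve \eqref{B1} once $C_0$ is a large absolute constant. Proposition~\ref{p:near} improves the second bound in \eqref{B3}. For $|y-y_0|\le\frac15$ and $\rho\le T/100$, Proposition~\ref{p:hol} gives
\[
|U^\flat|^2\le\tfrac1{3\pi}\log(1+\Gamma)+o(1)<0.044^2 .
\]
By Lemma~\ref{l:ode}, \eqref{omega}, and \eqref{Uflat}, $|U^\flat|$ changes by $o(1)$ for $T/100\le\rho\le T$. For the other $y$ we have $|\tU^\flat|\les\eps$. Thus $|\tU^\flat|\le0.045$.

In the sector $|y-y_0|\le\frac1{10}$ we have $t\le2.2\rho$. Hence
\[
t^{\frac12}\|\varphi(t)\|_{L^\infty}\le C\eps+\sqrt{2.2}\,\bigl(0.09+\|\tW-\tW^\flat\|_{L^\infty_x}\bigr).
\]
Since $3\cdot2.2\cdot0.09^2<0.054<\frac1{15}$, \eqref{strich} improves \eqref{B2}.
\end{proof}

\subsection*{Existence of $d$}
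We use a shooting argument, as in \cite{CMM,LS}. Let $|d|\le\eps^{3/2}$. By Proposition~\ref{p:boot}, continuity, and Lemma~\ref{l:basic}, the solution exists and satisfies \eqref{B1}--\eqref{B3} as long as \eqref{trap} holds. When $t|a_+|=\eps^{3/2}$, \eqref{weq} gives $\pt(t|a_+|)\ge\nu\eps^{3/2}-C\eps_1^2>0$. So the exit from \eqref{trap} is transversal, and a finite exit time depends continuously on $d$. If every $d$ had a finite exit time, the sign of $a_+$ at that time would be continuous on $[-\eps^{3/2},\eps^{3/2}]$, with opposite values at the endpoints. This is impossible. Hence for some $d$ all the preceding estimates hold with $T=\infty$. In particular,
\begin{equation}\label{conj}
\|\varphi(t)\|_{L^\infty}\les t^{-\frac12}(\eps+\eps^2\log t)\qquad\text{for all }t\ge1 .
\end{equation}

\subsection*{Uniqueness of $d$}
Suppose that two values of $d$ give global solutions with $\|\varphi\|_{L^\infty}\les\eps$. Their difference $v$ solves $(\pt^2+L)v=O(\eps)v$. Let $p=|a_+[v]|$ and $r^2=a_-[v]^2+\|\cJ^*v\|_E^2$. Then
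\[
p'\ge\nu p-C\eps(p+r),\qquad r'\le C\eps(p+r),\qquad r(1)=0<p(1).
\]
So $r\le p$ for all times, and $p$ grows exponentially. But $a[v]$ and $a[v]''$ are bounded, and hence so is $a[v]'$. This is a contradiction.

\section{Conclusion of the Proofs of Theorems~\ref{thm1} and~\ref{thm2}}\label{s:log}

From now on $T=\infty$ and $\eps_1\simeq\eps$. We know that $U^\flat$ is bounded. A logarithm remains in \eqref{conj} because \eqref{noloss} allows each dyadic scale between $\rho^{-1}$ and $\rho^{-1/2}$ to contribute $\eps^2$. We now show that the emitted waves do not focus in this way.

\begin{proposition}\label{p:log}
We have $\|\tU-\tU^\flat\|_{L^\infty}\les\eps$ for all $\rho\ge1$.
\end{proposition}

\subsection{A parametrix for the emitted waves}

For $0\le y<y_0$ put
\[
z=y_0-y,\qquad t'=\rho\cosh z=2t-\sqrt3x,\qquad s=\rho\sinh z,\qquad j=s^2/\rho\simeq\rho z^2 .
\]
Then $\cP=\partial_{t'}^2-\partial_s^2+1$. Call a function $E$ on $\{j\ge1\}$ \emph{small} if, for each $\rho$, its root mean square over each dyadic interval in $z$ is $O(j^{-c})$.

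The function $W^2-(W^\flat)^2$ is small. For $z\le\frac15$ this follows from \eqref{noloss} and \eqref{besov}. For $z\ge\frac15$ it follows from \eqref{Fb} and \eqref{UF}. Moreover, $\beta(y)=\lim_{\rho\to\infty}|U^\flat|^2$ exists almost everywhere, and $|U^\flat|^2-\beta$ is small. For $z\le\frac15$ this follows from Lemma~\ref{l:ode} and the $L^2$ bound in \eqref{omega}. For $z\ge\frac15$ it follows from the proof of Proposition~\ref{p:away}. Finally, the averages of $|U|^3$ at the scale $\rho^{-1/2}$ are bounded, so \eqref{Weq} gives
\begin{equation}\label{Uder}
|\partial_y^kU^\flat|\les\rho^{\frac k2},\qquad |\partial_\rho U^\flat|+|\partial_\rho^2U^\flat|\les\rho^{-1}+z^2\rho^{-\frac12}.
\end{equation}
The last term accounts for $H$ near $y=0$.

Let $\tau(y)=\int_0^ydy'/\sinh(y_0-y')$. Then $\partial_{t'}\tau=\rho^{-1}$ and $\partial_s\tau=O(s^{-1})$. Regard $\beta$ as a function of $\tau$, and define
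\[
\Phi=-3\int\zeta(\varsigma)\int_0^{\tau+\varsigma j^{-1/4}}\beta(\tau')\,d\tau'\,d\varsigma .
\]
As a function of $(\tau,\log j)$, $\Phi$ has bounded first derivatives, second derivatives of size $O(j^{1/4})$, and $j\partial_j\Phi=O(j^{-1/4})$.

We claim that $\rho\,\partial_{t'}\Phi+3\beta$ is small. On a dyadic interval in $z$, replace $\beta$ by $|U^\flat(\rho')|^2$, where $\rho'z^2\simeq j^{1/4}$. The error is small. By \eqref{Uder} the new function has $\tau$-derivative $O(j^{1/8})$, so averaging at the scale $j^{-1/4}$ changes it by $O(j^{-1/8})$. This proves the claim.

For a function $\cB(s)$ define
\[
\cV[\cB]=2\Re\Bigl\{\vartheta(j)\cB(s)e^{it'+i\Phi}\Bigl(1-\frac{3(U^\flat)^2e^{2i\rho}}{4\rho(1+\cosh z)}-\frac{3(\overline{U^\flat})^2e^{-2i\rho}}{4\rho(1-\cosh z)}\Bigr)\Bigr\},
\]
extended by zero to $x\ge\frac{\sqrt3}2t$.

\begin{lemma}\label{l:par}
Suppose that $|\cB^{(k)}(s)|\le B(s)(s^{-1}+h)^k$ for $k\le2$, and that $0\le h\le\rho^{-1/2}$. Then
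\[
|(\cP-3\varphi^2)\cV[\cB]|\les\rho^{-1}B(s)(E+h\rho^{\frac12})\qquad\text{with $E$ small}.
\]
\end{lemma}

\begin{proof}
Let $g=\vartheta(j)\cB e^{i\Phi}$. Up to errors of the stated form,
\[
\cP(ge^{it'})=e^{it'}(2i\partial_{t'}+\partial_{t'}^2-\partial_s^2)g=6\rho^{-1}|U^\flat|^2ge^{it'} .
\]
The Lorentzian squares of the gradients of $t'\pm2\rho$ are $5\pm4\cosh z$. So, to leading order, $\cP$ multiplies the two correction terms by $-4(1\pm\cosh z)$. Their amplitudes are $O(B/j)$. Since $\partial_{t'}=\cosh z\,\partial_\rho+\rho^{-1}\sinh z\,\partial_y$, \eqref{Uder} bounds all lower order terms by $\rho^{-1}Bj^{-1/2}$. Thus $\cP\cV[\cB]=3\rho^{-1}(W^\flat)^2\cdot2\Re(ge^{it'})$ up to admissible errors. It remains to recall that $\varphi^2=\rho^{-1}W^2$ and that $W^2-(W^\flat)^2$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{p:log}}

\smallskip\noindent{\bf Step 1: Approximation of $Z\varphi$.}
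Let $\cB_0(s)=-i\sqrt3\gamma A^2(s/\sqrt3)^{-3i|A|^2}$ and $v=Z\varphi-\cV[\cB_0]$. In $x\ge4\log t$, Lemma~\ref{l:par} gives $\cP v=3\varphi^2v+\cO(\eps t^{-1/2-c})$. On $\mathcal L$ we have $\Phi=O(t^{-1/4})$ and $s=\sqrt3t+O(\log t)$. So $|v|_1=\cO(\eps t^{-c})$ there, by \eqref{oncurve}, \eqref{bb}, and \eqref{basy}. This bounds the energy flux through $\mathcal L$. With \eqref{B2} we get $\|v\|_E\les\eps t^{1/2-c}$ in $x\ge4\log t$.

This bounds $\|\chi\rho^{1/2}v\|_\cE$ on average over dyadic intervals in $\rho$. By \eqref{hypen} and \eqref{strich}, the bound then holds for every $\rho$. Hence, for a fixed $0<c_1<\frac1{10}$,
\begin{equation}\label{step1}
\bigl\|\tW_y-\chi\rho^{\frac12}\cV[\cB_0]\bigr\|_\cE\les\eps\rho^{\frac12-c_1}.
\end{equation}

\smallskip\noindent{\bf Step 2: Approximation of $\Delta_h\tW$.}
For small $h$ let
\[
\cB_h(s)=\cB_0(s)\int_0^he^{ih's}\,dh',\qquad G_h=\chi\rho^{\frac12}\cV[\cB_h],\qquad v_h=\Delta_h\tW-G_h,\qquad \rho_1=h^{-1/(1-c_1)} .
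\]
Lemma~\ref{l:par} applies with $B(s)\simeq\eps^2\min\{h,s^{-1}\}$. We claim that
\begin{equation}\label{step2}
\|v_h\|_\cE\les\eps h^{\frac12}(h^2\rho)^c\qquad\text{for }\rho_1\le\rho\le h^{-2}.
\end{equation}

The shift $y\mapsto y-h'$ changes $t'$ by $h's+O(h^2\rho)$. It changes the other factors in $\cV[\cB_0]$ by a relative amount $O(h\rho^{1/2})$. Integrating \eqref{step1} over $h'\in[0,h]$ therefore gives
\[
\|v_h(\rho_1)\|_\cE\les\eps h\rho_1^{\frac12-c_1}+\eps^2h^2\rho_1\les\eps h^{\frac12+c}.
\]

Now let $\rho\simeq R\in[\rho_1,h^{-2}]$. Then $\lambda\ge h^{1/2}$ and $(hR)^{-1}\le\lambda^c$. We have $\|G_h\|_\cE\les\eps^2h^{1/2}$, and the part of this norm where $\chi\ne1$ is $\les\eps^2R^{-1/2}$. Sum Lemma~\ref{l:par} over dyadic $s$, using $j\simeq(sh/\lambda)^2$. Together with \eqref{diffeq}, \eqref{force}, and \eqref{strich}, this gives
\[
\|\cH v_h-\rho^{-1}\Pi_hv_h\|_{L^1(\rho\simeq R;L^2)}\les\eps h^{\frac12}\lambda^c .
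\]
With $\ell$ as in Lemma~\ref{l:osc}, we also have $\|S_\ell G_h\|_\cE\les\eps^2h\ell^{-1/2}=\eps^2h^{1/2}\lambda^{1/3}$. Indeed, the part of $G_h$ with $s\les\ell^{-1}$ has this size. For $s\gtrsim\ell^{-1}$ an integration by parts gains the factor $(\ell s)^{-1}$, because $\partial_yt'=-s$ and $\rho^{1/2}\les\ell^{-1}$.

By this bound and \eqref{low}, Lemma~\ref{l:osc} applies to $v_h$ with $B\simeq\eps h^{1/2}$. So $\|v_h\|_\cE^2$ grows by at most $C\eps^2h\lambda^c$ on each dyadic interval. Summing gives \eqref{step2}.

\smallskip\noindent{\bf Step 3: Summation over scales.}
Let $P_h$ be the Littlewood-Paley projection to $y$-frequencies in $[\frac1{2h},\frac2h]$. It can be written as the composition of $\Delta_h$, or of $h\partial_y$, with a similar multiplier. For $\rho^{-1+c_1}\le h\le\rho^{-1/2}$, \eqref{step2} and Bernstein's inequality give
\[
\|P_h\tU\|_{L^\infty}\les\bigl\||G_h|+|\partial_\rho G_h|\bigr\|_{L^\infty}+h^{-\frac12}\|v_h\|_\cE\les\eps(h^2\rho)^c .
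\]
For $h\le\rho^{-1+c_1}$, \eqref{step1} gives $\|P_h\tU\|_{L^\infty}\les\eps(h\rho^{1/2}+h^{1/2}\rho^{1/2-c_1})$. Both bounds sum over dyadic $h$ to $O(\eps)$. By \eqref{noloss}, the remaining low frequency part of $\tU$ differs from $\tU^\flat$ by $O(\eps)$. \qed

\begin{proof}[Proof of Theorem~\ref{thm1}]
Propositions~\ref{p:away} and~\ref{p:log}, together with \eqref{B3}, give $\|\varphi(t)\|_{L^\infty}\les t^{-1/2}$. With \eqref{conj} this is \eqref{main}, after undoing the shift in time. The bound on $d$ and its uniqueness were proved in Section~\ref{s:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Proposition~\ref{p:away} gives \eqref{locasy}; undoing the shift in time only changes the phase of $A$. By the proof of that proposition and \eqref{Fb}, for every $t\ge1$,
\[
|A|=|F(t,0)|+O(\eps t^{-c})=|F(1,0)|+O(\eps t^{-c}+\eps^{\frac32}t^{\frac1{12}}).
\]
Since $\cJ1=Y_2$, we have $|F(1,0)|=(8\pi)^{-1/2}|\jap{Y_2,\varphi_0-i\varphi_1}|$. Taking $t=\eps^{-3}$ proves \eqref{Asize}.

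After the shift in time, the ray in the theorem satisfies $y=y_0+O(t^{-1})$ and $\rho=\frac t2+O(1)$. On it, $t(\psi^2+4\dot\psi^2)=8|U|^2+o(1)$. So \eqref{rayasy} follows from Propositions~\ref{p:hol} and~\ref{p:log}.

These two propositions also show that $|U|^2\le\frac1{3\pi}\log(1+\Gamma)+o(1)$ for $|y-y_0|\le\eps$, and that $|U|=o(1)$ for $\eps\le|y-y_0|\le\frac15$. With Proposition~\ref{p:away} this gives the upper bound in \eqref{limsup}. If $A\ne0$, the sine in Proposition~\ref{p:hol} with $y_*=y_0$ equals $\pm1$ along a sequence $\rho\to\infty$. Since $\partial_\rho U^\flat=O(\rho^{-1})$ at $y=y_0$, within time $2\pi$ of each such $\rho$ the function $|W|$ takes the value $2|U^\flat|+o(1)$. This gives the lower bound.
\end{proof}

\end{document}
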